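\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\wt}{\widetilde}
\newcommand{\pa}{\partial}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Pic}{\operatorname{Pic}}
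\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Nlc}{\operatorname{Nlc}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Nrat}{\operatorname{Nrat}}

\title[Singularities of generalized theta divisors]
{Singularities of generalized theta divisors on the moduli of $G$-bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Bun_G$ be the moduli stack of $G$-bundles on a smooth projective complex curve, where $G$ is simple and simply connected,
and let $\LL$ be the positive generator of its Picard group. We prove that every divisor in $|\LL|$ is normal and has rational singularities,
and that the pair $(\Bun_G,\frac{1}{k}D)$ is log canonical for every $D\in|\LL^k|$. These are non-abelian analogs of theorems of Koll\'ar and of
Ein and Lazarsfeld. We deduce the corresponding statements for the coarse moduli space and compute its $\alpha$-invariant.
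\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g$ over $\C$, and let $G$ be a simple simply connected algebraic group.

The Picard group of the stack $\Bun_G$ of $G$-bundles on $C$ is infinite cyclic (see \cite{LS}, \cite{F-loop}). We denote by $\LL$ its positive generator.
Sections of $\LL^k$ are known as {\it generalized theta functions of level $k$}, and their zero loci as generalized theta divisors.
The dimension of the space of these functions is given by the Verlinde formula (see \cite{F-Ver}).
Our subject is the question of how singular an individual generalized theta divisor can be.

For classical theta functions the answer is known. Let $(A,\theta)$ be a principally polarized abelian variety. Koll\'ar proved that the pair
$(A,\theta)$ is log canonical (see \cite[Thm.\ 17.13]{Kol}). Ein and Lazarsfeld showed in \cite{EL} that $(A,\frac{1}{k}D)$ is log canonical for every $D\in|k\theta|$,
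and that $\theta$ is normal with rational singularities whenever it is irreducible. For Jacobians the last statement is a theorem of Kempf \cite{Kempf}.
Hacon \cite{Hacon} proved that $(A,\frac{1}{k}D)$ is klt if all the components of $D$ have multiplicity less than $k$.

In the non-abelian case, the results that we know of concern determinantal divisors, such as the locus of vector bundles of slope $g-1$ having a nonzero section
(see \cite{Laszlo}, \cite{CMT}). An arbitrary generalized theta function comes with no determinantal description, even at level one. The proofs of Koll\'ar,
Ein--Lazarsfeld and Hacon use twisting by $\Pic^0$, which is trivial for $\Bun_G$.

We prove that all of the above statements hold for $\Bun_G$, for every group and every curve. Namely, for any $D\in|\LL^k|$ the pair $(\Bun_G,\frac{1}{k}D)$
is log canonical, and it is klt unless $D=k\Theta$ with $\Theta\in|\LL|$. Furthermore, every $\Theta\in|\LL|$ is normal and has rational singularities
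(see Theorem \ref{main-thm}). For $g\ge2$, the assertions about log canonical pairs and rational singularities descend to the coarse moduli space $M_G$ of semistable bundles.
Thus, every member of the basic linear system on the moduli space of vector bundles with trivial determinant has rational singularities.
We also find the $\alpha$-invariant (the global log canonical threshold) of the Fano variety $M_G$:
$$\alpha(M_G)=\frac{1}{2h^\vee},$$
where $h^\vee$ is the dual Coxeter number (see Theorem \ref{coarse-thm}).

We prove three further versions of these results. Theorem \ref{parahoric-thm} treats torsors under parahoric group schemes, and so applies to conformal blocks with marked points.
Theorem \ref{GL-thm} treats vector bundles of any rank and degree with varying determinant; in rank one it is the theorem of Ein and Lazarsfeld for Jacobians, which we use
in the proof. Theorem \ref{char-p-thm} says that in positive characteristic the divisors in $|\LL|$ are strongly $F$-regular.
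Note that for vector bundles of rank $r$ and degree $d$ not divisible by $r$, the basic theta divisors have level $r/\gcd(r,d)>1$.
For them we only get a lower bound for the log canonical threshold, which we do not claim to be sharp.

The closest earlier work on the side of methods is that of Hwang \cite{Hwang1}, \cite{Hwang2}. His product theorem shows that the locus where a divisor of small degree is not log canonical propagates along
families of curves. Smirnov \cite{Smirnov} applied it to the $\P^1$-fibrations of a flag variety, and obtained in this way a new proof of a bound due to Pasquier \cite{Pasquier}.
We follow the same scheme, using the $\P^1$-fibrations associated with the affine simple roots. The additional ingredient is an inequality for
log discrepancies (Lemma \ref{main-ineq-lem}), which also covers the borderline cases, and in particular shows that the locus of non-rational singularities propagates.
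For a product of projective lines this recovers the theorem of Bath, Musta\c{t}\u{a} and Walther \cite{BMW} that an irreducible square-free polynomial defines a hypersurface with rational
singularities. The positive characteristic version of their theorem is proved in \cite{CDNV}.

Here is the plan of the paper. Section \ref{P1-sec} contains the local results on divisors in $Y\times\P^1$.
In Section \ref{ruled-sec} we introduce ruled stacks, prove a general theorem on their divisors, and explain how to pass to good quotients.
In Section \ref{Bun-sec} we construct rulings on the stacks of bundles. The main theorems are stated and proved in Sec.\ \ref{main-thm-sec}.

The ground field is $\C$ unless stated otherwise.

\section{Divisors on $\P^1$-bundles}\label{P1-sec}

\subsection{Log discrepancies}\label{discr-sec}

Let $X$ be a normal Gorenstein variety. By a {\it divisorial valuation} over $X$ we mean a valuation $v=e\cdot\ord_E$ of $\C(X)$, where $e$ is a positive integer and $E$ is a prime divisor
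on a resolution $X'\to X$. Its {\it center} is the image of $E$ in $X$. We call $v$ {\it exceptional} if the center has codimension $\ge2$.
For an effective $\Q$-Cartier $\Q$-divisor $\Delta$ we set
$$A_X(v)=e\cdot(1+\ord_E K_{X'/X}),\qquad a(v,\Delta)=A_X(v)-v(\Delta).$$
Let $\Nlc(\Delta)$ (resp., $\Nklt(\Delta)$) be the union of the centers of all $v$ with $a(v,\Delta)<0$ (resp., $a(v,\Delta)\le0$).
The pair $(X,\Delta)$ is {\it log canonical} (resp., {\it klt}) if this set is empty.

Assume now that $X$ is smooth. For a reduced divisor $D$, let $\Nrat(D)$ be the union of the centers of all exceptional $v$ with $a(v,D)\le0$.
This is the zero locus of the adjoint ideal of $D$. Hence, by \cite[Prop.\ 3.1]{EL} (see also \cite[Prop.\ 9.3.48]{Laz}), it is the set of points at which
$D$ fails to be normal with rational singularities.

Each of these three loci can be read off from a log resolution. Therefore, it is closed and its formation commutes with smooth pull-back.
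Since $X$ is smooth, it is contained in the support of the divisor.

\subsection{An inequality for valuations}

Let $Y$ be a smooth variety, $X=Y\times\P^1$, and let $p:X\to Y$ be the projection. We denote by $t$ the coordinate on $\P^1$.
The {\it degree} of a divisor on $X$ is its degree on the fibers of $p$. A prime divisor is {\it horizontal} if it dominates $Y$, and {\it vertical} otherwise.

Let $v$ be a divisorial valuation over $X$, and let $w$ be its restriction to $\C(Y)$. If $w$ is trivial then $v$ is a multiple of the order along a horizontal prime divisor of $X$.
Otherwise, $w$ is a divisorial valuation over $Y$ (see \cite[Lem.\ 4.1]{BHJ}). In this case we consider its Gauss extension $\wt{w}$ to $\C(X)$, given by
$$\wt{w}\Bigl(\sum_j f_jt^j\Bigr)=\min_j w(f_j),\qquad f_j\in\C(Y).$$
If $w=e\cdot\ord_{E'}$ then $\wt{w}=e\cdot\ord_{E'\times\P^1}$. Thus, $A_X(\wt{w})=A_Y(w)$, and the center of $\wt{w}$ is $p^{-1}(p(Z))$, where $Z$ is the center of $v$.

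\begin{lemma}\label{main-ineq-lem}
Let $m$ be a positive integer, and let $D$ be an effective divisor on $X$ of degree $\le m$. If $w$ is nontrivial then
$$a(\wt{w},\tfrac{1}{m}D)\le a(v,\tfrac{1}{m}D).$$
\end{lemma}

\begin{proof}
Both sides are homogeneous in $v$, so we can assume that $v=\ord_E$. Replacing $t$ by $t^{-1}$ if necessary, we can assume that $v(t)\ge0$.
Let us shrink $Y$ around the generic point of the center of $w$, so that $\omega_Y$ has a generator $\eta$, and $D$ is given on $Y\times\A^1$ by a polynomial
$$f=\sum_{j=0}^m f_jt^j,\qquad f_j\in\OO(Y).$$

\medskip

\noindent
{\bf Step 1}. Set $K=\C(X)$ and $n=\dim X$. Let $\OO_v\sub K$ be the valuation ring and $\pi$ a uniformizer.
Let $\Omega_v\sub\Omega_{K/\C}$ be the $\OO_v$-submodule generated by the forms $dh/h$, $h\in K^*$. It is the stalk of $\Omega^1_{X'}(\log E)$ at the generic point of $E$, so it is free of rank $n$.
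The dual lattice $T_v$ consists of the derivations $\xi$ of $K$ such that $v(\xi h)\ge v(h)$ for all $h\in K$.

For a nonzero rational $j$-form $\beta$, let $v(\beta)$ be the largest integer $s$ with $\beta\in\pi^s\cdot{\bigwedge}^j\Omega_v$. By the definition of the log discrepancy,
$$A_X(v)=v(dt\wedge\eta).$$
Let $w=e\cdot\ord_{E'}$, and let $\pi'\in\C(Y)$ be a uniformizer for $E'$. For the same reason, $\eta$ is the product of a generator of ${\bigwedge}^{n-1}\Omega_w$ with $\pi'$ raised to the power $A_Y(\ord_{E'})$.
Since $v(\pi')=e$, and $\Omega_w$ maps to $\Omega_v$, we get
\begin{equation}\label{eta-ineq}
v(\eta)\ge A_Y(w).
\end{equation}

\medskip

\noindent
{\bf Step 2}. Let $\pa=\pa/\pa t$, and let $\rho$ be the smallest integer such that $\xi:=\pi^\rho\pa$ lies in $T_v$. Then
\begin{equation}\label{der-ineq}
v(\pa h)\ge v(h)-\rho\quad\text{for all } h\in K.
\end{equation}
Taking $h=t$ we see that $\rho\ge v(t)\ge0$.
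The vector $\xi$ is a part of a basis of $T_v$, so the contraction with $\xi$ does not change the valuation of an $n$-form.
The contraction of $dt\wedge\eta$ with $\xi$ is $\pi^\rho\eta$. Hence, by \eqref{eta-ineq},
\begin{equation}\label{A-ineq}
A_X(v)=\rho+v(\eta)\ge\rho+A_X(\wt{w}).
\end{equation}

\medskip

\noindent
{\bf Step 3}. By Taylor's formula,
$$f_j=\frac{1}{j!}\sum_{l=0}^{m-j}\frac{(-t)^l}{l!}\,\pa^{j+l}f.$$
Since $v(t)\ge0$ and $\rho\ge0$, inequality \eqref{der-ineq} gives $w(f_j)\ge v(f)-m\rho$ for every $j$. In other words,
$$\tfrac{1}{m}v(D)\le\rho+\tfrac{1}{m}\wt{w}(D).$$
Subtracting this from \eqref{A-ineq} we get the assertion.
\end{proof}

\subsection{Propagation of singularities along the fibers}

Let us say that a subset of $X=Y\times\P^1$ is {\it saturated} if it is a union of fibers of $p$.
Part (i) of the next result is a form of Hwang's product theorem (see \cite{Hwang1}, \cite{Hwang2}).

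\begin{prop}\label{saturated-prop}
Let $D$ be an effective divisor on $X$ of degree $d\le m$.

\noindent
(i) The set $\Nlc(\frac{1}{m}D)$ is saturated.

\noindent
(ii) If all the components of $D$ have multiplicity $<m$, then $\Nklt(\frac{1}{m}D)$ is saturated.

\noindent
(iii) Assume that $D$ is reduced, and that either $d=0$, or $d=1$ and $D$ has no vertical components. Then $\Nrat(D)$ is saturated.
\end{prop}

\begin{proof}
(i) Suppose $a(v,\frac{1}{m}D)<0$. A horizontal prime divisor has multiplicity at most $m$ in $D$, so the restriction $w$ of $v$ to $\C(Y)$ is nontrivial.
By Lemma \ref{main-ineq-lem}, the center of $\wt{w}$ is contained in $\Nlc(\frac{1}{m}D)$. This center is saturated and contains the center of $v$.

\noindent
(ii) Under our assumption, the inequality $a(v,\frac{1}{m}D)\le0$ already forces $w$ to be nontrivial, and we argue as in (i).

\noindent
(iii) If $d=0$ then $D$ is the pull-back of a divisor on $Y$, and the assertion follows from the compatibility with smooth pull-back.
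Assume that $d=1$, and let $v$ be an exceptional valuation with $a(v,D)\le0$. Since $v$ is exceptional, $w$ is nontrivial, and Lemma \ref{main-ineq-lem} gives $a(\wt{w},D)\le0$.
In particular, the center of $\wt{w}$ is contained in $D$. This center is saturated and $D$ has no vertical components, so $\wt{w}$ is exceptional.
Hence, its center is contained in $\Nrat(D)$.
\end{proof}

We will also need the following consequence of Lemma \ref{main-ineq-lem}.

\begin{cor}\label{coefficient-cor}
Let $U$ be a smooth variety, and let $f\in\OO(U)[t_1,\ldots,t_n]$ have degree $\le m$ in each $t_i$. Assume that $f$ has a nonzero coefficient $b\in\OO(U)$ such that
$(U,\frac{1}{m}\div(b))$ is log canonical. Then $(U\times\A^n,\frac{1}{m}\div(f))$ is log canonical.
\end{cor}

\begin{proof}
Let $D$ be the closure of $\div(f)$ in $U\times(\P^1)^n$. It has degree $\le m$ with respect to each of the $n$ projections.
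Suppose $a(v_0,\frac{1}{m}D)<0$. For $j=1,\ldots,n$, let $v_j$ be obtained from $v_{j-1}$ by restricting along the projection that forgets $t_j$, and then taking the Gauss extension.
As in the proof of Proposition \ref{saturated-prop}(i), we see by induction that these restrictions are nontrivial and that $a(v_j,\frac{1}{m}D)<0$.

Again by induction, the value of $v_j$ on a polynomial in $t_1,\ldots,t_j$ over the field $\C(U)(t_{j+1},\ldots,t_n)$ is the minimum of the values of $v_0$ on its coefficients.
Thus, $v_n$ is the Gauss extension in all the variables of $w:=v_0|_{\C(U)}$. Therefore,
$$a(v_n,\tfrac{1}{m}D)\ge A_U(w)-\tfrac{1}{m}w(b)\ge0,$$
which is a contradiction.
\end{proof}

\subsection{The case of positive characteristic}\label{char-p-sec}

In this subsection the ground field is algebraically closed of characteristic $\ell>0$, and $q$ denotes a power of $\ell$.

For an ideal ${\mathfrak b}$ on a smooth variety $X$, let ${\mathfrak b}^{[1/q]}$ be the smallest ideal ${\mathfrak j}$ such that ${\mathfrak b}$ is contained in the Frobenius power ${\mathfrak j}^{[q]}$.
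If $(e_i)$ is a basis of $\OO_X$ over the subring of $q$th powers, and $h=\sum h_i^qe_i$, then $(h)^{[1/q]}$ is generated by the $h_i$ (see \cite[Prop.\ 2.5]{BMS}).
It follows that this operation commutes with smooth pull-back. It also follows that for $X=Y\times\A^1$,
\begin{equation}\label{root-eq}
\Bigl(\sum_{j<q}h_jt^j\Bigr)^{[1/q]}=(h_0,\ldots,h_{q-1})^{[1/q]}\cdot\OO_X,\qquad\text{where } h_j\in\OO(Y).
\end{equation}

For an effective divisor $D$ with a local equation $f$, and an integer $a\ge1$, let $N_{a,q}(D)$ be the zero locus of $(f^a)^{[1/q]}$. It consists of the points $x$ such that $f^a\in\fm_x^{[q]}$.
The {\it $F$-pure threshold} of $D$ at $x$ is the supremum of the ratios $a/q$ such that $x\notin N_{a,q}(D)$.
For reduced $D$, let $N_F(D)\sub D$ be the locus where $D$ is not strongly $F$-regular. These loci are closed subsets of $D$, and they commute with smooth pull-back.

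\begin{prop}\label{saturated-p-prop}
Let $D$ be an effective divisor of degree $d$ on $Y\times\P^1$.

\noindent
(i) If $ad<q$ then $N_{a,q}(D)$ is saturated.

\noindent
(ii) Under the assumptions of Proposition \ref{saturated-prop}(iii), the set $N_F(D)$ is saturated.
\end{prop}

\begin{proof}
We can work locally on $Y$. It is enough to check that the intersection of our set with each of the two standard charts $Y\times\A^1$ is a union of fibers.
Let $D$ be given in such a chart by a polynomial $f$ of degree $\le d$. Part (i) follows by applying \eqref{root-eq} to $f^a$.

In part (ii) the case $d=0$ is clear, so let $d=1$ and $f=f_0+f_1t$. If $f_1=0$ then $f$ is invertible, since $D$ has no vertical components, and there is nothing to check.
Otherwise, $f_1$ does not vanish on any component of $D$, and $D$ is smooth where $f_1\neq0$. By Glassbrenner's criterion \cite{Glass}, $D$ is strongly $F$-regular at $x\in D$ if and only if
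$f_1f^{q-1}\notin\fm_x^{[q]}$ for some $q$. For $x\notin D$ the latter condition holds as well. Thus, $N_F(D)$ is the common zero locus of the ideals $(f_1f^{q-1})^{[1/q]}$,
and we apply \eqref{root-eq} again.
\end{proof}

\section{Ruled stacks}\label{ruled-sec}

\subsection{Divisors of small degree}

Let $\XX$ be a smooth algebraic stack, locally of finite type over the ground field. By a point of $\XX$ we mean an isomorphism class of objects over this field.
The loci defined in Sec.\ \ref{discr-sec} and \ref{char-p-sec} commute with smooth pull-back, so they make sense for divisors on $\XX$.

We call a morphism $p:\XX\to\YY$ a {\it $\P^1$-fibration} if $\YY$ is covered by smooth morphisms $Y\to\YY$ from smooth varieties, such that $\XX\times_{\YY}Y\simeq Y\times\P^1$ over $Y$.
We refer to the resulting smooth maps $Y\times\P^1\to\XX$ as charts. A {\it fiber} of $p$ is the set of points of $\XX$ lying over a given point of $\YY$.

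\begin{definition}
A {\it ruling} of $\XX$ is a collection of $\P^1$-fibrations $p_i:\XX\to\YY_i$, such that any two points of $\XX$ can be joined by a finite chain of fibers of the $p_i$.
\end{definition}

A ruled stack is connected, hence irreducible. For a divisor $D$ on it, we denote by $d_i(D)$ the degree of $\OO(D)$ on the fibers of $p_i$.
If $D$ is effective then $d_i(D)\ge0$. We will use the definition in the following way:
\begin{equation}\label{empty-eq}
\text{a proper subset of $\XX$ which is a union of fibers of each $p_i$ is empty.}
\end{equation}
For example, if $D$ is effective and $d_i(D)=0$, then the support of $D$ is a union of fibers of $p_i$. Hence, a nonzero effective divisor has $d_i(D)>0$ for some $i$.

\begin{theorem}\label{ruled-thm}
Let $\XX$ be a ruled stack, and let $D$ be an effective divisor with $d_i(D)\le m$ for all $i$, where $m\ge1$.

\noindent
(i) The pair $(\XX,\frac{1}{m}D)$ is log canonical.

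\noindent
(ii) This pair is klt if and only if all the components of $D$ have multiplicity $<m$.

\noindent
(iii) If $m=1$ and $D$ is a prime divisor, then $D$ is normal and has rational singularities.

\noindent
(iv) Assume instead that the ground field is algebraically closed of positive characteristic. Then the $F$-pure threshold of $D$ is $\ge1/m$ at every point.
If $m=1$ and $D$ is a prime divisor, then $D$ is strongly $F$-regular.
\end{theorem}

\begin{proof}
(i), (ii) Let us apply Proposition \ref{saturated-prop} in the charts of $p_i$. We see that $\Nlc(\frac{1}{m}D)$ is a union of fibers of each $p_i$.
Multiplicities of components are preserved by smooth pull-back, so the same is true for $\Nklt(\frac{1}{m}D)$ if all of them are $<m$.
These sets are contained in the support of $D$, so they are empty by \eqref{empty-eq}. The ``only if'' part of (ii) is clear.

\noindent
(iii) Fix $i$ with $d_i(D)=1$. The union $B$ of the fibers of $p_i$ contained in $D$ is closed. It is different from $D$, since a general fiber meets $D$ and is not contained in it.
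As $D$ is irreducible, $B$ has codimension $\ge2$ in $\XX$. Therefore, the pull-back of $D$ to a chart of $p_i$ is reduced and has no vertical components.
Thus, Proposition \ref{saturated-prop}(iii) applies for all $i$, and $\Nrat(D)$ is empty by \eqref{empty-eq}.

\noindent
(iv) We repeat the same arguments using Proposition \ref{saturated-p-prop}. They show that $N_{a,q}(D)$ is empty whenever $a/q<1/m$, and that $N_F(D)$ is empty if $m=1$ and $D$ is prime.
\end{proof}

\subsection{Passing to good quotients}

Boutot's theorem \cite{Boutot} says that a good quotient of a variety with rational singularities by a reductive group has rational singularities.
We need a version of it for pairs. Statements of this kind are known for pure morphisms in general, and we include a short proof of the case that we use.

Recall that to a function $u$ on a smooth variety, and a point of its zero locus, one attaches the {\it minimal exponent} $\wt{\alpha}(u)$ (infinite at a smooth point).
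The log canonical threshold of $u$ at this point is $\min(\wt{\alpha}(u),1)$. By results of Saito, the hypersurface $u=0$ has a rational singularity if and only if $\wt{\alpha}(u)>1$
(see \cite{Saito1}), and $\wt{\alpha}(u+h)=\wt{\alpha}(u)+\wt{\alpha}(h)$ for a homogeneous polynomial $h$ in additional variables (see \cite{Saito2}).

\begin{lemma}\label{quotient-lem}
Let a reductive group $H$ act on a smooth variety $R$, with a good quotient $\pi:R\to M$, and assume that $M$ is Gorenstein.
Let $D$ be an effective Cartier divisor on $M$, and let $0<c\le1$ be a rational number. If $(R,c\,\pi^*D)$ is log canonical then so is $(M,cD)$.
\end{lemma}

\begin{proof}
We can assume that $M$ is affine and $D=\div(u)$. Choose integers $0<n<s$ with $1-n/s<c$, and set $h=y_1^s+\ldots+y_n^s$, so that $\wt{\alpha}(h)=n/s$ at the origin.
The hypersurface $u+h=0$ in $R\times\A^n$ is smooth where $y\neq0$. At its other points the minimal exponent is at least $c+n/s>1$, so it has rational singularities.

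Its quotient by $H$ is the hypersurface $W\sub M\times\A^n$ given by the same equation. By Boutot's theorem, $W$ has rational singularities. It is Gorenstein, hence canonical.
By inversion of adjunction (see \cite[Thm.\ 5.50]{KM}), the pair $(M\times\A^n,W)$ is log canonical in a neighborhood of $W$.

Let $w$ be a divisorial valuation over $M$, and set $b=w(u)$. We have to show that $A_M(w)\ge cb$. For $b=0$ this holds since $M$ has Gorenstein rational singularities.
For $b>0$, consider the divisorial valuation $v$ over $M\times\A^n$ given by
$$v\Bigl(\sum_\gamma f_\gamma y^\gamma\Bigr)=\min_\gamma\,(s\cdot w(f_\gamma)+b|\gamma|).$$
Its log discrepancy is $sA_M(w)+nb$, and $v(u+h)=sb>0$. Hence, $sA_M(w)+nb\ge sb$, that is, $A_M(w)\ge(1-n/s)b$. It remains to let $1-n/s$ tend to $c$.
\end{proof}

\section{Application to the moduli of bundles}\label{Bun-sec}

\subsection{Rulings by Hecke modifications}\label{Hecke-sec}

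Let $\GG$ be a parahoric Bruhat--Tits group scheme over $C$, in the sense of \cite{Heinloth}, with a semisimple simply connected generic fiber.
The stack $\Bun_{\GG}$ of $\GG$-torsors is smooth and locally of finite type. For a point $x\in C$, let $\OO_x$ be the completed local ring and $K_x$ its field of fractions.

Assume that $I=\GG(\OO_x)$ is an Iwahori subgroup of $\GG(K_x)$. Let $P_i\supset I$ be the parahoric subgroups associated with the affine simple roots,
and let $\GG_i$ be the group scheme which agrees with $\GG$ away from $x$ and has $\GG_i(\OO_x)=P_i$. The natural map
$$p_i:\Bun_{\GG}\to\Bun_{\GG_i}$$
is the fibration with the fiber $P_i/I\simeq\P^1$ (see \cite[Sec.\ 8]{PR}), associated with the restriction of the universal torsor to an infinitesimal neighborhood of $x$.
In particular, it is a $\P^1$-fibration.

\begin{lemma}\label{ruling-lem}
The maps $p_i$ form a ruling of $\Bun_{\GG}$.
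\end{lemma}

\begin{proof}
By the uniformization theorem (see \cite{DS} for constant groups and \cite[Thm.\ 1]{Heinloth} in general), every $\GG$-torsor is trivial over $C\setminus\{x\}$.
Hence, the gluing map from $\GG(K_x)/I$ to the set of points of $\Bun_{\GG}$ is surjective. For $\gamma\in\GG(K_x)$ and $\delta\in P_i$, the images of $\gamma I$ and $\gamma\delta I$ lie in the same fiber of $p_i$.
It remains to recall that, the generic fiber being simply connected, the subgroups $P_i$ generate $\GG(K_x)$.
\end{proof}

\begin{example}\label{constant-ex}
Let $G$ be simple and simply connected, and let $\Bun_{G,x}$ be the stack of $G$-bundles with a reduction to a Borel subgroup $B$ at $x$. It has the form $\Bun_{\GG}$ with $\GG$ as above,
and the projection $\sigma:\Bun_{G,x}\to\Bun_G$ is a smooth fibration with the fiber $G/B$. Let the index $0$ correspond to the affine node of the Dynkin diagram.
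For $i\neq0$, the map $\sigma$ factors through $p_i$. The pull-back of $\LL$ to the affine Grassmannian is the generator of the Picard group having degree $1$ on the Schubert line $P_0/I$
(see \cite{LS}, \cite{F-loop}). Thus, for $D\in|\LL^k|$,
\begin{equation}\label{degrees-eq}
d_0(\sigma^*D)=k,\qquad d_i(\sigma^*D)=0\ \text{ for } i\neq0.
\end{equation}
By \cite{DS} and \cite{F-loop}, this example, including Lemma \ref{ruling-lem} for $\Bun_{G,x}$, is valid over an algebraically closed field of any characteristic.
\end{example}

\subsection{Vector bundles with varying determinant}\label{GL-sec}

Let $\Bun_{r,d}$ be the stack of vector bundles on $C$ of rank $r\ge2$ and degree $d$. For a vector bundle $F$ of rank $k\ge1$, let $\LL_F$ be the line bundle on $\Bun_{r,d}$ with the fibers
$\det R\Gamma(C,E\ot F)^{-1}$. Note that $\LL_F^n=\LL_{F^{\oplus n}}$. We fix a divisor $D\in|\LL_F|$.

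\begin{lemma}\label{det-fibers-lem}
The set $\Nlc(\frac{1}{k}D)$ is a union of fibers of $\det:\Bun_{r,d}\to\Pic^d(C)$.
\end{lemma}

\begin{proof}
Fix $x\in C$. Let $\XX$ be the stack of bundles $E\in\Bun_{r,d}$ with a full flag at $x$. We view its points as chains of bundles $(E_j)_{j\in\Z}$, where $E_0=E$, $E_{j+r}=E_j(x)$, and $E_{j}/E_{j-1}$ has length $1$.
For $i\in\Z/r$, forgetting all $E_j$ with $j\equiv i$ gives a $\P^1$-fibration $p_i$. The pull-back of $\LL_F$ is trivial on the fibers of $p_i$ for $i\neq0$.
On a fiber of $p_0$, the quotients $E_0/E_{-1}$ form the line bundle $\OO(-1)$, so $\LL_F$ has degree $k$.
By Proposition \ref{saturated-prop}(i), the preimage of $\Nlc(\frac{1}{k}D)$ in $\XX$ is a union of fibers of each $p_i$.

Finally, two points of $\XX$ with isomorphic determinants are joined by a chain of such fibers. This is Lemma \ref{ruling-lem} for the group scheme obtained from $\SL(E)$ by imposing an Iwahori level at $x$.
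\end{proof}

\begin{lemma}\label{family-lem}
There exist a smooth variety $Z$ and a morphism $\phi:Z\to\Bun_{r,d}$, such that $\det\circ\,\phi$ is surjective, $\phi(Z)\not\sub D$, and the pair $(Z,\frac{1}{k}\phi^*D)$ is log canonical.
\end{lemma}

\begin{proof}
Choose a bundle $E\notin D$, a point $x\in C$, and an integer $n$ such that $E(nx)$ is globally generated. By Bertini's theorem, $r$ general sections give an embedding $\OO(-nx)^{\oplus r}\hookrightarrow E$
whose cokernel is $\OO_{x_1}\oplus\ldots\oplus\OO_{x_N}$, the sum of skyscraper sheaves of length $1$ at distinct points.

Let $J$ be the Jacobian of $C$, with a theta divisor $\theta$. Let $\PP$ be the Poincar\'e bundle on $C\times J$, trivial along $\{x\}\times J$. Then its restrictions $\PP_y$ to $\{y\}\times J$ are algebraically trivial for all $y\in C$.
Set
$$V=(\PP\oplus\OO^{\oplus r-1})\ot\OO(-nx),\qquad Z=\P(V_{x_1})\times_J\ldots\times_J\P(V_{x_N}),$$
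where $\P(V_{x_i})$ is the bundle of lines in $V|_{\{x_i\}\times J}$. Taking the upper modification of $V$ along these lines, we get a morphism $\phi:Z\to\Bun_{r,d}$.
Its image contains $E$, and $\det\circ\,\phi$ is the projection to $J$ followed by a translation.

We have $\phi^*\LL_F\simeq Q\ot\OO(k,\ldots,k)$, where $Q=\det R\Gamma(C,V\ot F)^{-1}$ is a line bundle on $J$. For a line bundle $L$ on $C$, the bundle $\det R\Gamma(C,\PP\ot L)^{-1}$ differs from a translate of $\OO(\theta)$
by a product of factors $\PP_y^{\pm1}$. Filtering $F$ by line bundles, we deduce that $Q$ is algebraically equivalent to $\OO(k\theta)$. Therefore, the push-forward of $\phi^*\LL_F$ to $J$,
$$Q\ot\bigotimes_{i=1}^N S^k(V_{x_i}^*),$$
is a direct sum of line bundles algebraically equivalent to $\OO(k\theta)$. The equation of $\phi^*D$ has a nonzero component $b$ in one of these summands.
This summand has the form $\OO(k\theta')$ for a translate $\theta'$ of $\theta$. By the theorem of Ein and Lazarsfeld \cite[Prop.\ 3.5]{EL} recalled in the Introduction, the pair $(J,\frac{1}{k}\div(b))$ is log canonical.

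Over an open subset $U\sub J$ on which $Q$ and all $\PP_{x_i}$ are trivial, $Z$ is covered by the standard charts $U\times\A^{N(r-1)}$. In each chart $\phi^*D$ is given by a polynomial of degree $\le k$ in every variable,
and $b$ is one of its coefficients. Now we apply Corollary \ref{coefficient-cor}.
\end{proof}

\subsection{Main theorems}\label{main-thm-sec}

Until Theorem \ref{coarse-thm} the genus of $C$ is arbitrary.

\begin{theorem}\label{main-thm}
Let $G$ be a simple simply connected group, and let $D\in|\LL^k|$ be a divisor on $\Bun_G$, where $k\ge1$.

\noindent
(i) The pair $(\Bun_G,\frac{1}{k}D)$ is log canonical.

\noindent
(ii) This pair is klt unless $D=k\Theta$ for some $\Theta\in|\LL|$.

\noindent
(iii) Every $\Theta\in|\LL|$ is reduced, irreducible, normal, and has rational singularities.
\end{theorem}

\begin{proof}
We use the ruled stack $\Bun_{G,x}$ of Example \ref{constant-ex}. Since $\sigma$ is smooth and surjective with irreducible fibers, it takes prime divisors to prime divisors under pull-back,
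and all the assertions about singularities can be checked on $\Bun_{G,x}$. In view of \eqref{degrees-eq}, part (i) follows from Theorem \ref{ruled-thm}(i).

Write $D=\sum m_jD_j$ with prime $D_j\in|\LL^{k_j}|$. A nonzero effective divisor on a ruled stack has a positive degree for some $p_i$, so $k_j\ge1$ by \eqref{degrees-eq}.
Since $\sum m_jk_j=k$, either all $m_j$ are less than $k$, or $D=k\Theta$ with $\Theta\in|\LL|$ a prime divisor. In particular, every divisor in $|\LL|$ is prime.
Now (ii) and (iii) follow from the corresponding parts of Theorem \ref{ruled-thm}.
\end{proof}

\begin{cor}
For $D\in|\LL^k|$, the locus of points where $D$ has multiplicity $\ge jk$ has codimension $\ge j$ in $\Bun_G$.
For $\Theta\in|\LL|$ and $j\ge2$, the locus of points where $\Theta$ has multiplicity $\ge j$ has codimension $\ge j+1$.
\end{cor}

\begin{proof}
In a smooth chart, consider the order of vanishing $v$ at the generic point of a component of this locus. Its log discrepancy is equal to the codimension of the component.
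The first assertion follows from $a(v,\frac{1}{k}D)\ge0$. In the second case $v$ is exceptional, since $\Theta$ is reduced, and so $a(v,\Theta)>0$.
\end{proof}

\begin{theorem}\label{char-p-thm}
Let $C$ and $G$ be defined over an algebraically closed field of positive characteristic. Then the $F$-pure threshold of any $D\in|\LL^k|$ is at least $1/k$ at every point,
and every $\Theta\in|\LL|$ is strongly $F$-regular.
\end{theorem}

\begin{proof}
As in the proof of Theorem \ref{main-thm}, every $\Theta\in|\LL|$ is prime. It remains to apply Theorem \ref{ruled-thm}(iv) to $\Bun_{G,x}$.
\end{proof}

\begin{theorem}\label{parahoric-thm}
Let $\GG$ and $x$ be as in Sec.\ \ref{Hecke-sec}. Let $D$ be a nonzero effective divisor on $\Bun_{\GG}$, and set $m=\max_i d_i(D)$. Then $m\ge1$ and $(\Bun_{\GG},\frac{1}{m}D)$ is log canonical.
This pair is klt unless $D$ has a component of multiplicity $m$. If $m=1$ then every component of $D$ is normal and has rational singularities.
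\end{theorem}

\begin{proof}
This follows from Lemma \ref{ruling-lem} and Theorem \ref{ruled-thm}. For the last assertion we note that $d_i(D')\le d_i(D)$ for every component $D'$ of $D$.
\end{proof}

For instance, let $D$ be the divisor of a conformal block of level $k$, viewed as a section of a line bundle on the stack of $G$-bundles with Borel reductions at the marked points (see \cite{LS}).
If $\lambda$ is the weight at the marked point $x$, then the numbers $d_i(D)$ are the affine Dynkin labels of $\lambda$ at level $k$, up to the order. Thus, $m\le k$, and $m$ can be much smaller than $k$.

\begin{theorem}\label{GL-thm}
Let $F$ be a vector bundle of rank $k\ge1$, and let $D\in|\LL_F|$ be a divisor on $\Bun_{r,d}$. Then the pair $(\Bun_{r,d},\frac{1}{k}D)$ is log canonical.
\end{theorem}

\begin{proof}
Log canonical thresholds do not increase under pull-back by a morphism of smooth varieties whose image is not contained in the divisor (see \cite[Ex.\ 9.5.8]{Laz}).
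Let us apply this to the base change of the morphism $\phi$ of Lemma \ref{family-lem} to a smooth atlas of $\Bun_{r,d}$. We get that $\phi(Z)$ is disjoint from $\Nlc(\frac{1}{k}D)$.
But $\phi(Z)$ meets every fiber of $\det$, so $\Nlc(\frac{1}{k}D)$ is empty by Lemma \ref{det-fibers-lem}.
\end{proof}

Now assume that $g\ge2$. Let $M_G$ (resp., $U(r,d)$) be the coarse moduli space of semistable $G$-bundles (resp., vector bundles). We will use the following standard facts.
\begin{itemize}
\item The semistable locus of each stack has the form $[R/H]$, with $R$ smooth and $H$ reductive, and the coarse moduli space is the good quotient of $R$.
The complement of this locus has codimension $\ge2$, so sections of line bundles extend to the whole stack.
\item The varieties $M_G$ and $U(r,d)$ are Gorenstein, and the pull-back of $\omega_{M_G}$ to the stack is $\LL^{-2h^\vee}$ (see \cite{KN}, \cite{DN}).
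If $\chi(E\ot F)=0$ for $E\in\Bun_{r,d}$, then $\LL_F$ descends to $U(r,d)$ (see \cite{DN}).
\item The stable $G$-bundles whose automorphism group is the center of $G$ form an open substack, which is a gerbe over a smooth open subset of $M_G$.
Its complement has codimension $\ge2$, except when $G=\SL_2$ and $g=2$ (see \cite[Thm.\ II.6]{F-stable}, \cite{BH}). In the latter case $M_G\simeq\P^3$.
\end{itemize}
Recall that $\alpha(M_G)$ is the supremum of the numbers $c$ such that $(M_G,c\Delta)$ is log canonical for every effective $\Q$-divisor $\Delta\sim_{\Q}-K_{M_G}$.

\begin{theorem}\label{coarse-thm}
Assume that $g\ge2$.

\noindent
(i) Let $D$ be an effective Cartier divisor on $M_G$, such that the pull-back of $\OO(D)$ to the stack is $\LL^k$ with $k\ge1$. Then $(M_G,\frac{1}{k}D)$ is log canonical.
The same is true for any divisor $D\in|\LL_F|$ on $U(r,d)$, where $k$ is the rank of $F$.

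\noindent
(ii) For every $\Theta\in|\LL|$, the image of the semistable part of $\Theta$ in $M_G$ is normal and has rational singularities.

\noindent
(iii) One has $\alpha(M_G)=1/(2h^\vee)$.
\end{theorem}

\begin{proof}
(i) The pull-back of $D$ extends to the whole stack, so the assertion follows from Theorems \ref{main-thm}(i) and \ref{GL-thm}, together with Lemma \ref{quotient-lem}.

\noindent
(ii) This image is the good quotient of the preimage of $\Theta$ in $R$. Hence, we can apply Theorem \ref{main-thm}(iii) and Boutot's theorem.

\noindent
(iii) Let $\Delta\sim_{\Q}-K_{M_G}$ be effective. Choose $n>0$ such that $n\Delta\in|-nK_{M_G}|$. Applying (i) to $D=n\Delta$ and $k=2h^\vee n$, we see that $(M_G,\frac{1}{2h^\vee}\Delta)$ is log canonical.
Thus, $\alpha(M_G)\ge1/(2h^\vee)$.

It remains to find an anticanonical divisor with a component of multiplicity $2h^\vee$. For $G=\SL_2$ and $g=2$, we take a plane in $\P^3$ with multiplicity $4$.
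In all the other cases we choose a nonzero section $s$ of $\LL$. It exists because the Verlinde formula expresses $\dim H^0(\Bun_G,\LL)$ as a nonempty sum of positive numbers (see \cite{F-Ver}).
The section $s^{2h^\vee}$ descends to a section of $\omega_{M_G}^{-1}$. The divisor of $s$ is nonzero, so it meets the open substack which is a gerbe over its image in $M_G$.
Hence, the descended section vanishes to order $2h^\vee$ along a prime divisor of $M_G$.
\end{proof}

For $G=\SL_r$, the line bundle $\LL$ descends to the ample generator of $\Pic(M_G)$, and part (ii) says that every divisor in the corresponding linear system is normal and has rational singularities.

\end{document}
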